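# A short proof of norm convergence for polynomial ergodic averages

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short, self-contained proof of Austin's theorem that the averages $\frac1N\sum_{n\le N}T^{n^2}f_1\cdot T^{n^2}S^nf_2$ converge in $L^2$ for commuting $T,S$. The proof consists of one Cauchy–Schwarz estimate, applied five times. It also bounds the number of fluctuations of the averages by a polynomial in the reciprocal of their size. The same estimate proves Walsh's theorem on nilpotent polynomial averages with a bound of this kind, as asked for by Avigad and Rute.

## 1. Introduction

Let $(X,\mu)$ be any probability space. An *automorphism* is an operator $f\mapsto f\circ T$, where $T$ is an invertible measure-preserving transformation. We write it as $f\mapsto Tf$, and products of automorphisms are compositions of operators.

Let $\mathcal B$ be the set of measurable functions $X\to[-1,1]$. It is closed under products. Automorphisms are linear and multiplicative, and they preserve integrals and $\mathcal B$.

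**Theorem 1.** *Let $T,S$ be commuting automorphisms and let $f_1,f_2\in L^\infty(\mu)$. Then the averages*

$$A_N=\frac1N\sum_{n=1}^N T^{n^2}f_1\cdot T^{n^2}S^nf_2$$

*converge in $L^2(\mu)$. Moreover, if $f_1,f_2\in\mathcal B$, then for all $J\ge1$ and all positive integers $N_0<\dots<N_J$,*

$$\sum_{j=1}^J\|A_{N_j}-A_{N_{j-1}}\|_1\le 7J^{31/32}.\tag{1}$$

### Previous proofs

The convergence statement is due to Austin [1, 2]. His proofs construct extensions of the system, describe their characteristic factors, and use Moore cohomology.

Walsh [15] then proved convergence for all polynomial averages generated by a nilpotent group, extending Tao's theorem [12] on linear iterates of commuting transformations. Walsh's argument was recast by Tao [13] using nonstandard analysis and by Austin [3] using couplings, and was extended by Zorin-Kranich [16]. These versions of Walsh's argument are the simplest earlier proofs of the convergence in Theorem 1 that I know.

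Walsh's proof has an algebraic part and an analytic part. The algebraic part shows that a certain reduction eventually trivializes any polynomial average. The analytic part carries information back through one reduction. It uses:

- a metastable reformulation of convergence [15, Theorem 3.2];
- a Hahn–Banach decomposition for a family of norms [15, Proposition 2.3];
- an inverse lemma [15, Lemma 3.4] and a truncation argument;
- an iterated pigeonhole argument over nested growth functions [15, Proposition 3.5].

The version in [3] instead enlarges the acting group, constructs a limiting coupling, and invokes a theorem on extending group actions.

### Previous quantitative results

Avigad and Rute [4] asked for variational inequalities, or uniform bounds on the number of fluctuations, in the theorems of Tao and Walsh.

For linear iterates of commuting transformations, Towsner [14] proved that uniform bounds exist. Norm-variation estimates were proved by Durcik, Kovač, Škreb and Thiele [8] for two transformations, and by van Doorn, Durcik, Roos, Slavíková and Thiele [7] for any number. For polynomial iterates of distinct degrees, Kosz, Mirek, Peluse, Wan and Wright [10] obtained pointwise convergence with variational estimates. None of these results covers the averages of Theorem 1.

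### What is new

The new ingredient is Lemma 2, which replaces the whole analytic part of Walsh's proof. We induct on the *sum* of the increments of the averages over finitely many scales. This quantity is a seminorm, so a bound on it survives averaging over auxiliary parameters. In Walsh's proof, that averaging is what requires the iterated pigeonhole argument.

The complete proof of Theorem 1 is in Sections 2 and 3. It works with finite sums on the original space. It uses no decomposition of functions, no extension of the system and no compactness. It does not use any earlier ergodic theorem, including von Neumann's.

Section 4 is not needed for Theorem 1. It extends (1) to all of Walsh's averages. To my knowledge, both (1) and this extension are new. For linear commuting averages, the exponents in [7, 8] are better than ours.

**Borrowed ideas.** The reduction (4), the dual functions $\sigma_j$ and the shift of their summation variable come from Walsh [15], who builds on Tao [12]. Expanding the square of a sum of functions attached to different scales also occurs in the proof of [15, Proposition 2.3], which follows Gowers. Power savings in the number of scales were obtained by repeated Cauchy–Schwarz, in a real-variable setting, by Durcik, Kovač and Thiele [9] and in [7]. The induction in Section 4 is a form of Bergelson's PET induction [5], developed further in [6, 11, 15].

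## 2. The main lemma

Fix $J\ge1$ and positive integers $N_0<\dots<N_J$. For a sequence $u=(u_n)_{n\ge1}$ in $\mathcal B$ and $1\le j\le J$, put

$$w_j=\frac{1_{[1,N_j]}}{N_j}-\frac{1_{[1,N_{j-1}]}}{N_{j-1}},\qquad D_ju=\sum_{n\ge1} w_j(n)u_n,\qquad V(u)=\frac1J\sum_{j=1}^J\|D_ju\|_1 .$$

Thus $D_ju$ is the difference between the averages of $u$ of lengths $N_j$ and $N_{j-1}$. In particular, $V(u)=0$ if $u_n$ does not depend on $n$.

We need two facts about the weights. First,

$$\sum_n|w_j(n)|=\frac{2(N_j-N_{j-1})}{N_j}\le2.\tag{2}$$

Second, the intervals $[1,N]$ and $[n+1,n+N]$ differ in at most $2n$ integers. So for any sequence $(\phi_m)$ in $\mathcal B$ and any $n\ge1$,

$$\Big|\sum_m w_j(m)\phi_m-\sum_m w_j(m)\phi_{n+m}\Big|\le\frac{4n}{N_{j-1}}.\tag{3}$$

**Lemma 2.** *Let $u_n=a_n\cdot U_nf$, where $a_n,f\in\mathcal B$ and the $U_n$ are arbitrary automorphisms. For $m\ge1$ and $h\in\mathcal B$, define the reduced sequence*

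$$u^{m,h}_n=a_n\cdot U_nU_{n+m}^{-1}(h\,a_{n+m}).\tag{4}$$

*Let $v=\sup_{m,h}V(u^{m,h})$. Then*

$$V(u)^2\le 4v+\frac{20}{J}.$$

*Proof.* Put

$$h_j=\operatorname{sgn}(D_ju)\in\mathcal B,\qquad \sigma_j=\sum_m w_j(m)\,U_m^{-1}(h_ja_m).$$

Then $|\sigma_j|\le2$ by (2). For every bounded real function $\phi$, invariance of $\mu$ gives

$$\int\sigma_i\phi\,d\mu=\int h_i\sum_n w_i(n)\,a_n\cdot U_n\phi\,d\mu.\tag{5}$$

Taking $\phi=f$ gives $\int\sigma_if\,d\mu=\|D_iu\|_1$. Sum over $i$ and apply Cauchy–Schwarz:

$$J^2V(u)^2\le\int\Big(\sum_{i=1}^J\sigma_i\Big)^2d\mu\le4J+2\sum_{j=1}^J\sum_{i<j}\int\sigma_i\sigma_j\,d\mu.\tag{6}$$

Fix $j$. For each $n$, inequality (3) with $\phi_m=a_n\cdot U_nU_m^{-1}(h_ja_m)$ reads

$$\Big|a_n\cdot U_n\sigma_j-\sum_m w_j(m)\,u_n^{m,h_j}\Big|\le\frac{4n}{N_{j-1}}.$$

Insert this in (5) with $\phi=\sigma_j$. Since $w_i$ is supported on $[1,N_i]$, the identity in (2) gives

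$$\int\sigma_i\sigma_j\,d\mu\le\sum_m|w_j(m)|\,\|D_iu^{m,h_j}\|_1+\frac{8(N_i-N_{i-1})}{N_{j-1}}.$$

Now sum over $i<j$. The sequence $u^{m,h_j}$ does not depend on $i$, so $\sum_{i<j}\|D_iu^{m,h_j}\|_1\le Jv$. The error terms telescope to at most $8$. Hence

$$\sum_{i<j}\int\sigma_i\sigma_j\,d\mu\le2Jv+8.$$

By (6), $J^2V(u)^2\le4J^2v+20J$. ∎

For integers $b\ge0$, set $\varepsilon_b=7J^{-2^{-b}}$. Since $4\varepsilon_b+20/J\le48J^{-2^{-b}}\le\varepsilon_{b+1}^2$, the lemma gives the following rule:

$$V(u^{m,h})\le\varepsilon_b\ \text{ for all }m,h\quad\Longrightarrow\quad V(u)\le\varepsilon_{b+1}.\tag{7}$$

## 3. Proof of Theorem 1

In Steps 1–3, the functions $f_i$ are arbitrary elements of $\mathcal B$. In each use of (7), $U_nf$ is the last factor of $u_n$, and $a_n$ is the product of the other factors.

**Step 1.** *If $R_1,\dots,R_k$ are commuting automorphisms and $u_n=f_0\prod_{i=1}^kR_i^nf_i$, then $V(u)\le\varepsilon_k$.*

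For $k=0$ we have $V(u)=0$. For $k\ge1$ take $U_n=R_k^n$. Then $U_nU_{n+m}^{-1}=R_k^{-m}$, so

$$u_n^{m,h}=\big(f_0\cdot R_k^{-m}(hf_0)\big)\prod_{i=1}^{k-1}R_i^n\big(f_i\cdot R_k^{-m}R_i^mf_i\big).$$

This has the same form with $k-1$ in place of $k$. The claim follows from (7) by induction.

**Step 2.** *If $\ell\in\mathbb Z$ and $u_n=T^{\ell n}f_1\cdot T^{n^2}f_2$, then $V(u)\le\varepsilon_4$.*

Take $U_n=T^{n^2}$. Then $U_nU_{n+m}^{-1}=T^{-2mn-m^2}$, so

$$u_n^{m,h}=T^{\ell n}f_1\cdot T^{-2mn}\big(T^{-m^2}h\big)\cdot T^{(\ell-2m)n}\big(T^{\ell m-m^2}f_1\big).$$

Apply Step 1 with $k=3$, and then (7).

**Step 3.** *If $u_n=T^{n^2}f_1\cdot T^{n^2}S^nf_2$, then $V(u)\le\varepsilon_5$.*

Take $U_n=T^{n^2}S^n$. Then $U_nU_{n+m}^{-1}=T^{-2mn-m^2}S^{-m}$, so

$$u_n^{m,h}=T^{-2mn}\big(T^{-m^2}S^{-m}h\big)\cdot T^{n^2}\big(f_1\cdot S^{-m}f_1\big).$$

Apply Step 2 with $\ell=-2m$, and then (7). Since $\varepsilon_5=7J^{-1/32}$, this proves (1).

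**Convergence.** By bilinearity we may assume $f_1,f_2\in\mathcal B$. Suppose $(A_N)$ is not Cauchy in $L^1$. Then there is $\eta>0$ such that every $N$ has some $N'>N$ with $\|A_{N'}-A_N\|_1\ge\eta$. Choose $N_0<N_1<\cdots$ successively in this way. Then (1) gives $\eta J\le7J^{31/32}$ for every $J$, which is false for large $J$.

So $(A_N)$ is Cauchy in $L^1$. Since $|A_N|\le1$, we have

$$\|A_{N'}-A_N\|_2^2\le2\|A_{N'}-A_N\|_1,\tag{8}$$

and therefore $(A_N)$ converges in $L^2$. ∎

## 4. All nilpotent polynomial averages

Let $G$ be a group of automorphisms that is nilpotent of class at most $c$, and let $d\ge1$. Let $P$ be the group of sequences $\mathbb Z\to G$ generated, under pointwise multiplication, by the sequences $n\mapsto T^{Q(n)}$. Here $T$ ranges over $G$, and $Q$ over integer-valued polynomials of degree at most $d$. Write $e$ for the identity of $P$.

**Theorem 3.** *For every $k\ge1$ there is $\delta=\delta(c,d,k)\in(0,1]$ with the following property. Let $p_1,\dots,p_k\in P$ and $f_1,\dots,f_k\in\mathcal B$, and put*

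$$A_N=\frac1N\sum_{n=1}^N\prod_{i=1}^kp_i(n)f_i .$$

*Then for all $J\ge1$ and all positive integers $N_0<\dots<N_J$,*

$$\sum_{j=1}^J\|A_{N_j}-A_{N_{j-1}}\|_1\le7J^{1-\delta}.$$

*In particular, $(A_N)$ converges in $L^2$.*

Given (7), it remains to show that a bounded number of reductions leads to constant sequences. This is the algebraic part of Walsh's argument; compare [15, Theorem 4.2]. We include a proof that gives the stated uniformity. Let $\tau$ be the shift $(\tau p)(n)=p(n+1)$, which is a group automorphism of $P$.

**Lemma 4.** *There are subgroups $\{e\}=P_0\le P_1\le\dots\le P_s=P$, with $s=\sum_{i=1}^c(id+1)$, such that $q^{-1}\cdot\tau^mq\in P_{r-1}$ whenever $1\le r\le s$, $q\in P_r$ and $m\ge1$.*

*Proof.* Let $\Gamma_1=P$ and $\Gamma_{i+1}=[\Gamma_i,P]$. Since $P\le G^{\mathbb Z}$, we have $\Gamma_{c+1}=\{e\}$. Write the abelian groups $L_i=\Gamma_i/\Gamma_{i+1}$ additively, and let $\Delta=\tau-1$ act on them. We show by induction that $\Delta^{id+1}L_i=0$.

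On a generator $T^{Q(n)}$ of $L_1$, the map $\Delta$ replaces $Q(n)$ by $Q(n+1)-Q(n)$. This proves the case $i=1$.

The commutator induces a biadditive map $L_i\times L_1\to L_{i+1}$ whose image generates $L_{i+1}$. It satisfies

$$\Delta[x,y]=[\Delta x,\tau y]+[x,\Delta y].$$

Thus $\Delta^{(i+1)d+1}[x,y]$ is a sum of terms $[\Delta^\alpha x,\tau^\alpha\Delta^\beta y]$ with $\alpha+\beta=(i+1)d+1$. Each term vanishes, because $\alpha\ge id+1$ or $\beta\ge d+1$. This completes the induction.

Refine the lower central series by the preimages in $\Gamma_i$ of the subgroups $\Delta^tL_i$, for $0\le t\le id+1$. The resulting chain is $\tau$-invariant and has $s$ steps, with repetitions allowed. The shift acts trivially on each successive quotient, and hence so do its powers. ∎

Define an ultrametric on $P$ by

$$\rho(p,q)=\min\{r:p^{-1}q\in P_r\}.$$

A *family* is a finite set $F\subset P$ containing $e$. A sequence has *type $F$* if it is of the form $u_n=\prod_{p\in F}p(n)f_p$ with all $f_p\in\mathcal B$.

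Given $g\in F\setminus\{e\}$ and $m\ge1$, put

$$p^*(n)=g(n)g(n+m)^{-1}p(n+m),\qquad F^*=\{p,\ p^*:p\in F\setminus\{g\}\}.$$

Then $F^*$ is a family and $|F^*|\le2|F|$.

Suppose $u$ has type $F$, and take $U_n=g(n)$ and $f=f_g$ in (4). Then $u^{m,h}$ has type $F^*$. To see this, absorb $h$ into the factor $f_e$ of $a_{n+m}$, and merge factors that carry the same element of $P$.

With $q=g^{-1}p$ we have $p^{-1}p^*=q^{-1}\cdot\tau^mq$. Lemma 4 therefore gives

$$\rho(p,p^*)<\rho(p,g)\qquad(p\ne g).\tag{9}$$

Call $g\in F$ a *pivot* of $F$ if it maximizes $\rho(e,g)$. For any $g\in P$ and $1\le r\le s$, let $W_r(F,g)$ be the number of distinct cosets $pP_{r-1}$ with $p\in F$ and $\rho(p,g)=r$. The *weight* is the vector

$$W(F,g)=\big(W_s(F,g),\dots,W_1(F,g)\big)\in\mathbb Z_{\ge0}^s .$$

We order weights lexicographically, which is a well-ordering.

**Lemma 5.** *Let $F\ne\{e\}$ be a family with pivot $g$. For every $m\ge1$, the family $F^*$ has a pivot $g'$ with $W(F^*,g')<W(F,g)$.*

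*Proof.* Let $R=\rho(e,g)\ge1$, so that $F\subset P_R$. If $p\in F$ and $\rho(p,g)=r\ge1$, then (9) gives $p^*\in pP_{r-1}$, and hence $\rho(p^*,g)=r$. It follows that

$$F^*\subset P_R,\qquad g\notin F^*,\qquad W(F^*,g)=W(F,g).$$

Suppose first that $F^*\subset P_{R-1}$. Any pivot $g'$ of $F^*$ then has $W_r(F^*,g')=0$ for all $r\ge R$. But $W_R(F,g)\ge1$ because $e\in F$, so the weight decreases.

Otherwise, choose $g'\in F^*\setminus P_{R-1}$ minimizing $t=\rho(g,g')$. Then $g'$ is a pivot of $F^*$ and $1\le t\le R$. Every element of $P_{R-1}$ has distance $R$ from $g$, so every element of $F^*$ has distance at least $t$ from $g$.

Since $gP_r=g'P_r$ for $r\ge t$, we have $W_r(F^*,g')=W_r(F^*,g)$ for $r>t$. Finally, $W_t(F^*,g)$ counts all left cosets of $P_{t-1}$ that meet $F^*\cap gP_t$, while $W_t(F^*,g')$ counts the same cosets except $g'P_{t-1}$. So the weight decreases in this case too. ∎

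*Proof of Theorem 3.* Define integers $b(W,K)$, for all $K\ge1$, by recursion on $W\in\mathbb Z_{\ge0}^s$. Set $b(0,K)=0$, and for $W\ne0$ set

$$b(W,K)=1+\max\big\{b(W',2K):W'<W,\ W'\in\{0,\dots,2K\}^s\big\}.$$

The maximum is over a finite nonempty set.

We claim that $V(u)\le\varepsilon_{b(W,K)}$ whenever $u$ has type $F$, where $|F|\le K$ and $F$ has a pivot $g$ with $W(F,g)=W$. We use induction on $W$.

If $W=0$, then $F=\{e\}$ and $V(u)=0$. If $W\ne0$, reduce with $U_n=g(n)$. By Lemma 5, each $u^{m,h}$ has the type of a family of size at most $2K$ with a pivot of weight $W'<W$. The entries of $W'$ are at most $2K$. Since $\varepsilon_b$ is nondecreasing in $b$, the induction hypothesis gives $V(u^{m,h})\le\varepsilon_{b(W,K)-1}$. Now (7) proves the claim.

Apply the claim to $F=\{e,p_1,\dots,p_k\}$. This gives the inequality with $\delta=2^{-b}$, where $b$ is the maximum of $b(W,k+1)$ over $W\in\{0,\dots,k+1\}^s$. Convergence follows as at the end of Section 3. ∎

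The following corollary answers the question of Avigad and Rute for Walsh's averages of bounded functions.

**Corollary 6.** *Let $A_N$ and $\delta$ be as in Theorem 3.*

1. *If $M_1<M_1'\le M_2<M_2'\le\dots\le M_K<M_K'$ and $\|A_{M_i'}-A_{M_i}\|_2\ge\eta>0$ for all $i$, then $K\le(28/\eta^2)^{1/\delta}$.*
2. *For every $r>2/\delta$ and all $N_0<\dots<N_J$,*

$$\sum_{j=1}^J\|A_{N_j}-A_{N_{j-1}}\|_2^r\le28^{r/2}\sum_{K=1}^\infty K^{-r\delta/2}<\infty .$$

*For the averages of Theorem 1 with $f_1,f_2\in\mathcal B$, one may take $\delta=1/32$.*

*Proof.* For the first statement, apply Theorem 3, or (1), to the at most $2K$ distinct endpoints $M_i,M_i'$. By (8),

$$K\eta^2/2\le7(2K)^{1-\delta}\le14K^{1-\delta},$$

which rearranges to the stated bound. It follows that the $K$-th largest of the numbers $\|A_{N_j}-A_{N_{j-1}}\|_2$ is at most $(28K^{-\delta})^{1/2}$. Summing $r$-th powers gives the second statement. ∎
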